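\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\GL}{GL}
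\DeclareMathOperator{\SL}{SL}

\title{Multiplicities in log canonical models of Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how far the multiple fibers of a Fano fibration over a curve can be simplified without base change. We construct smooth Fano $n$-folds over $\CC(t)$ such that, in every log canonical Fano or log Calabi--Yau model, every component of the central fiber has multiplicity at least $n^{n/4-o(n)}$. In the opposite direction, we prove that cubics and intersections of quadrics in the Tsen--Lang range always have a model whose central fiber has canonical singularities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Fano variety over the function field of a complex curve has two natural kinds of models. Regular models have a reduced component in every fiber, because they have a section \cite{GHS}, but they are usually far from being Fano. The minimal model program produces Fano models, but these may have multiple fibers. After a base change the two properties can be combined \cite{LX}. Birational geometry does not allow base change, and there one has to look for the best model over the given curve.

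In this paper, we show that in high dimension all Fano models with log canonical singularities can have fibers of superexponential multiplicity. We describe this result in \S\ref{S:problem}, and a positive counterpart in \S\ref{S:positive}. We work over $\CC$.

\subsection{The multiplicity problem}\label{S:problem}
Let $Z$ be a smooth curve with function field $K$, and let $0\in Z$ be a point with local parameter $t$. A \emph{model} of a smooth projective $K$-variety $X_K$ is a normal variety $X$, projective over a neighborhood of $0$, with generic fiber $X_K$. We write $X_0$ for the fiber over $0$.

\begin{definition}
A model $X$ is of \emph{Calabi--Yau type} if, after shrinking the base, there is an effective $\QQ$-divisor $\Delta$ such that $(X,\Delta)$ is log canonical and $K_X+\Delta\sim_\QQ0$. For a Fano variety $X_K$, we denote by $\mu(X_K)$ the least multiplicity of a component of $X_0$, taken over all models $X$ of Calabi--Yau type.
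\end{definition}

Every log canonical model with $-K_X$ relatively semiample is of Calabi--Yau type. This includes all Mori fiber space models over $Z$.

A fiber of a terminal del Pezzo fibration has multiplicity at most $6$, by Mori and Prokhorov \cite{MP}. These multiple fibers can all be removed. Indeed, every del Pezzo surface over $K$ has a \emph{standard model}, which is terminal and has integral fibers and relatively ample anticanonical class. This is due to Corti in degree at least $2$ \cite{Cor}, and to Abban, Fedorchuk and Krylov in degree $1$ \cite{AFK}. Thus $\mu(X_K)=1$ when $\dim X_K\le2$.

In any dimension, Birkar bounded the multiplicities of fibers of terminal Fano fibrations over curves in terms of the dimension \cite{Bir}. Large multiplicities are easy to produce on toric fibrations. Those examples say nothing about $\mu$, since their generic fibers also have product models. The weakest form of the problem of standard models is therefore the following.

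\begin{problem}
Is $\mu(X_K)=1$ for every smooth Fano variety $X_K$? If not, is $\mu(X_K)$ bounded, or how fast must it grow with the dimension?
\end{problem}

\begin{theorem}\label{main}
Let $K=\CC(t)$. There are smooth Fano varieties $X_K$ of Picard number one with the following properties.
\begin{enumerate}
\item For every large $n$, there is one of dimension $n$ with
\[
\mu(X_K)\ge n^{\,n/4-o(n)}.
\]
\item For every $m\ge2$, there is one of dimension $6m$ such that, in every model of Calabi--Yau type, the multiplicity of every component of $X_0$ is divisible by $m$.
\item For every $n\ge6$, we have $\mu(X_K)>1$ for the hypersurface
\[
w^2=x_0^{2n}+t\,x_1^{2n}+t^3x_2^{2n}+\dots+t^{2n-1}x_n^{2n}
\quad\text{in }\PP_K(1,\dots,1,n).
\]
\end{enumerate}
\end{theorem}

So the theorem on standard models does not extend to high dimension, even if one allows log canonical singularities, an arbitrary boundary and reducible fibers, and asks only for one component whose multiplicity is at most exponential in $n$.

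\begin{remark}
Our examples are smooth double spaces of index one, which are birationally superrigid \cite{Puk88}. Hence the same bounds hold for every Mori fiber space that is birational to a model over the base.
\end{remark}

The varieties $X_K$ are twisted forms of a fixed double space $Y$ by an automorphism $g$. The main step is a numerical criterion in the spirit of Reid and Tai \cite{Reid}: a component of multiplicity $b$ can occur only if $g^b$ has a fixed point of small age (Proposition \ref{criterion}). The use of inversion of adjunction to restrict fiberwise birational maps is due to Park \cite{Park}, Pukhlikov \cite{Puk05} and Cheltsov \cite{Ch09}. We compare models through the weight of a pluricanonical form, as in \cite{MN}. Pukhlikov proved that anticanonical $\QQ$-divisors on a general double space are canonical \cite[Theorem 2]{Puk05}. We need a version for special double spaces that keeps track of all but two tangent directions (Lemma \ref{surface}).

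\subsection{The Tsen--Lang range}\label{S:positive}
Varieties of very low degree behave differently. Let $R=\mathcal O_{Z,0}$.

\begin{theorem}\label{positive}
Let $X_K\subset\PP^{N-1}_K$ be a smooth complete intersection of $r$ quadrics with $N>4r$, or a smooth cubic hypersurface with $N>9$. Then $X_K$ has a model $X\subset\PP^{N-1}_R$, a complete intersection of the same type, such that $X_0$ is a normal Fano variety with canonical singularities. In particular, $X$ is Gorenstein and terminal, and $\mu(X_K)=1$.
\end{theorem}

The model is a semistable model in the sense of Koll\'ar \cite{Kol}. We expect an analogue in every degree, but we do not prove it; see Section \ref{questions}.

\section{Anticanonical divisors on double spaces}

Let $n\ge3$, and let $f(x_0,\dots,x_n)$ be a form of degree $2n$ defining a smooth hypersurface $B\subset\PP^n$. Set
\[
Y=\{w^2=f(x)\}\subset\PP(1,\dots,1,n),
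\]
and let $\pi\colon Y\to\PP^n$ be the double cover. Then $H=\pi^*\mathcal O(1)$ equals $-K_Y$, and $\Pic Y=\ZZ H$ by the Lefschetz theorem.

\begin{definition}
A point $y\in Y$ is \emph{good} if $\pi(y)\notin B$, or if the Hessian matrix of $f$ has rank at least $3$ at $\pi(y)$. Local coordinates $z_1,\dots,z_n$ at $y$ are \emph{admissible} if $\pi(y)\in B$, or if they are pulled back from affine linear coordinates on $\PP^n$. A \emph{plane} through $y$ is a smooth surface germ defined by $n-2$ linear forms in the $z_j$.
\end{definition}

\begin{lemma}\label{surface}
Let $D\sim_\QQ-K_Y$ be an effective $\QQ$-divisor, and fix admissible coordinates at a good point $y$. Then for a general plane $\Pi$ through $y$, the pair $(\Pi,D|_\Pi)$ is log canonical at $y$.
\end{lemma}

\begin{proof}
The divisor $D$ is a convex combination of divisors $P/k$, with $P\in|kH|$ prime. We may therefore assume that $D=P/k$ and $y\in P$.

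\emph{Case I: $\pi(y)\notin B$.} The reduced hypersurface $P'=\pi(P)$ has degree at most $P\cdot H^{n-1}=2k$. The map $\pi$ is \'etale at $y$, and $P\le\pi^*P'$. By Bertini's theorem, a general plane through $\pi(y)$ meets $P'$ in a reduced curve $C$. It suffices to show that $(\PP^2,C/k)$ is log canonical.

This is a known bound \cite{Ch01}, whose proof we recall. Suppose that $(\PP^2,cC)$ is not klt for some $c<1/k$. As $c<1$, its non-klt locus is finite. For a general line $L$, the non-klt locus of $(\PP^2,cC+L)$ is then disconnected. But $-(K_{\PP^2}+cC+L)$ has degree $2-c\deg C>0$. This contradicts the connectedness theorem \cite[Corollary 5.49]{KM}.

\emph{Case II: $\pi(y)\in B$.} Choose affine coordinates centered at $\pi(y)$ in which
\[
f=u_n+q(u_1,\dots,u_n)+(\text{terms of degree}\ge3),
\]
with $q$ quadratic. Restriction to a hyperplane lowers the rank of a quadratic form by at most $2$. Hence the Hessian of $f$ is nonzero on the cone over the tangent hyperplane of $B$. By Euler's formula, the line $\pi(y)$ is in the radical of this restriction. It follows that $q_0=q(u_1,\dots,u_{n-1},0)$ is nonzero.

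The divisor $T=\{u_n=0\}\in|H|$ is prime. In the local coordinates $u_1,\dots,u_{n-1},w$ on $Y$, its equation begins with $w^2-q_0$, a quadratic form of rank at least $2$. If $P=T$, then $D|_\Pi$ is a node, which is log canonical.

If $P\ne T$, intersect the cycle $P\cdot T$ with $n-2$ general members of $|H|$ through $y$. The intersection is finite because $\pi$ is finite. We get
\[
2k\ge\mult_yP\cdot\mult_yT=2\mult_yP.
\]
Thus $\mult_y(D|_\Pi)=\mult_yD\le1$, and $(\Pi,D|_\Pi)$ is log canonical at $y$.
\end{proof}

\section{A numerical criterion for twisted forms}

\subsection{Twisted forms and ages}\label{S:twist}
Let $g$ be an automorphism of $Y$ that fixes $w$, multiplies each $x_j$ by an $M$-th root of unity, and preserves $f$. Set $\zeta=e^{2\pi i/M}$ and $V=Y\times\Aff^1_s$, and define
\[
\sigma\colon V\to V,\qquad \sigma(y,s)=(gy,\zeta s).
\]
The \emph{twist of $Y$ by $g$} is the generic fiber $X_K$ of $V/\langle\sigma\rangle\to\Aff^1_t$, where $t=s^M$. It becomes isomorphic to $Y$ over $\CC(s)$, so it is a smooth Fano variety of Picard number one.

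Suppose that a power $h$ of $g$ fixes a point $y\in Y$. Write the eigenvalues of $h^*$ on $\mathfrak m_y/\mathfrak m_y^2$ as $e^{2\pi i\alpha_j}$, with $0\le\alpha_1\le\dots\le\alpha_n<1$. The \emph{truncated age} of $h$ at $y$ is
\[
\age'_y(h)=\alpha_1+\dots+\alpha_{n-2}.
\]

To compute it, renumber the coordinates so that $x_0(y)\ne0$, and set
\begin{equation}\label{E:u}
u_j=x_j/x_0\quad(1\le j\le n),\qquad u_{n+1}=w/x_0^n.
\end{equation}
Write $h^*u_j=e^{2\pi i\beta_j}u_j$ with $0\le\beta_j<1$, and call $\beta_j$ the \emph{exponent} of $u_j$. The functions $u_j-u_j(y)$ generate $\mathfrak m_y$ and are eigenfunctions with the same exponents. Some $n$ of them form local coordinates, and we take the first $n$ when $\pi(y)\notin B$. These coordinates are admissible. In particular,
\begin{equation}\label{E:three}
\age'_y(h)\ \text{is the sum of all but three of the numbers}\ \beta_1,\dots,\beta_{n+1}.
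\end{equation}

\subsection{The criterion}

\begin{prop}\label{criterion}
Let $X$ be a model of Calabi--Yau type of the twist of $Y$ by $g$, and let $E$ be a component of $X_0$ of multiplicity $b$. Assume that all fixed points of $g^b$ are good. Then $g^b$ has a fixed point $y$ with $\age'_y(g^b)\le1$.
\end{prop}

\begin{proof}
The field $\CC(V)$ is a cyclic extension of $\CC(X)$ with group $\langle\sigma\rangle$. Choose a prime divisor $\widetilde E$ over $V$ lying above $E$, with ramification index $e$. The valuation $v=\ord_{\widetilde E}/e$ extends $\ord_E$, so $v(s)=b/M$. Its center on $V$ lies in $Y_0=Y\times\{0\}$. We estimate a log discrepancy of $\widetilde E$ in two ways.

\emph{Step 1: the upper bound.} Let $\Delta$ be a boundary as in the definition of Calabi--Yau type. Choose $l>0$ and a rational $l$-canonical form $\Omega$ on $X$ with $\divv\Omega=-l\Delta$. For a prime divisor $F$ over $X$ or over $V$, put
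\[
a(F)=1+\tfrac1l\ord_F\Omega.
\]
For $F$ over $X$, this is the log discrepancy of $(X,\Delta)$. So $a(F)\ge0$, and $a(E)\le1$ because $\Delta$ is effective. If $\widetilde F$ lies above $F$ with ramification index $e_F$, the Hurwitz formula gives $a(\widetilde F)=e_F\,a(F)$. Therefore
\[
c:=a(Y_0)\ge0\qquad\text{and}\qquad a(\widetilde E)\le e.
\]

Let $\cD$ be the closure in $V$ of the pullback of $\Delta|_{X_K}$. The map $Y_{\CC(s)}\to X_K$ is \'etale, so near $Y_0$ we have
\[
\tfrac1l\divv\Omega=-\cD+(c-1)Y_0.
\]
Hence $D=\cD|_{Y_0}$ is effective and $D\sim_\QQ-K_Y$. The log discrepancy of $\widetilde E$ with respect to $(V,\cD+Y_0)$ is
\begin{equation}\label{E:upper}
A=a(\widetilde E)-c\,\ord_{\widetilde E}(s)\le e.
\end{equation}

\emph{Step 2: the center is fixed by $g^b$.} Set $h=g^b$, and let $y$ be a closed point of the center of $v$. Renumber so that $x_0(y)\neq0$, and let $u_j$ and $\beta_j$ be as in \S\ref{S:twist}. Write $g^*u_j=\zeta^{k_j}u_j$. Then $u_j/s^{k_j}$ is $\sigma$-invariant, so its valuation is an integer. Thus
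\[
v(u_j)\equiv k_jb/M\equiv\beta_j\pmod\ZZ.
\]
Since $u_j$ is regular at $y$, we have $v(u_j)\ge0$, and so $v(u_j)\ge\beta_j$. In particular, $u_j(y)=0$ whenever $\beta_j>0$. Hence $h$ fixes $y$, and $v(u_j-u_j(y))\ge\beta_j$ for every $j$. We obtain admissible coordinates $z_1,\dots,z_n$ at $y$ with
\[
v(z_j)\ge\alpha_j,\qquad \alpha_1\le\dots\le\alpha_n.
\]

\emph{Step 3: the lower bound.} A general plane $\Pi$ through $y$ is defined by functions
\[
\ell_j=z_j-c_jz_{n-1}-c_j'z_n\qquad(1\le j\le n-2),
\]
with $c_j,c_j'\in\CC$. They satisfy $v(\ell_j)\ge\alpha_j$. Let $L_j=\{\ell_j=0\}\subset V$. Near $y$, the divisors $Y_0,L_1,\dots,L_{n-2}$ meet transversally along $\Pi$. By Lemma \ref{surface} and repeated inversion of adjunction \cite{Kaw}, the pair
\[
(V,\ \cD+Y_0+L_1+\dots+L_{n-2})
\]
is log canonical near $y$. The center of $\widetilde E$ contains $y$, so
\[
A\ge\sum_{j=1}^{n-2}\ord_{\widetilde E}(\ell_j)\ge e\cdot\age'_y(h).
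\]
Comparing with \eqref{E:upper} proves the proposition.
\end{proof}

\section{Examples}

We prove the three parts of Theorem \ref{main} in reverse order.

\subsection{Twisted Fermat double spaces}
Take $f=x_0^{2n}+\dots+x_n^{2n}$ and $M=2n$. Let $g$ fix $x_0$ and multiply $x_j$ by $\zeta^{2j-1}$ for $j\ge1$. In the invariant coordinates $x_j/s^{2j-1}$, the twist is the hypersurface of Part (3).

The eigenvalues of $g$ are distinct, so its fixed points lie over the coordinate points of $\PP^n$. For $j\ge1$, it changes the sign of $w/x_j^n$, and so exchanges the two points over the $j$-th coordinate point. The fixed points are thus the two points over $(1:0:\dots:0)$. They are good, and at each of them
\[
\age'_y(g)=\frac{1+3+\dots+(2n-5)}{2n}=\frac{(n-2)^2}{2n}.
\]
This exceeds $1$ for $n\ge6$. Proposition \ref{criterion} excludes $b=1$, which proves Part (3).

\subsection{Prescribed divisibility}
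The next lemma supplies double spaces all of whose points are good.

\begin{lemma}\label{rank}
Let $d\ge3$.
\begin{enumerate}
\item The Hessian matrix of a general form of degree $d$ in $k\ge5$ variables has rank at least $3$ at every nonzero point.
\item The Jacobian matrix of a general homogeneous map $\CC^4\to\CC^4$ of degree $d-1$ has rank at least $3$ at every nonzero point.
\end{enumerate}
\end{lemma}

\begin{proof}
At a fixed nonzero point, the Hessian defines a surjective linear map from forms to symmetric matrices. Symmetric matrices of rank at most $2$ have codimension $\binom{k-1}2$, which is greater than $\dim\PP^{k-1}$. This proves (1). Part (2) follows in the same way, since $4\times4$ matrices of rank at most $2$ have codimension $4>\dim\PP^3$.
\end{proof}

Let $n=6m$ and $M=m$. Divide the $n+1$ coordinates into blocks $x^{(1)},\dots,x^{(m)}$, each of size at least $6$. Take $f=\sum f_k(x^{(k)})$, with $f_k$ general of degree $2n$, and let $g$ multiply $x^{(k)}$ by $\zeta^k$. Then $B$ is smooth and $g$ preserves $f$. The Hessian is block diagonal, so all points are good by Lemma \ref{rank}(1).

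Suppose that $m\nmid b$, and put $p=m/\gcd(b,m)\ge2$. Every $p$-th root of unity is an eigenvalue of $g^b$ on at least six coordinates. At a fixed point $y$, at least six of the functions \eqref{E:u} therefore have exponent $(p-1)/p\ge1/2$. By \eqref{E:three}, we get $\age'_y(g^b)\ge3/2$. Proposition \ref{criterion} excludes $b$, which proves Part (2).

\subsection{Superexponential multiplicities}
We use a block version of Klein's cyclic form. Set $d=2n$, and write $n+1=4\ell+k$ with $5\le k\le8$. We assume that $\ell\ge3$. Divide the coordinates into one block $x'$ of size $k$ and blocks $x^{(j)}$ of size $4$, indexed by $j\in\ZZ/\ell$. Put
\begin{equation}\label{E:klein}
f=f_0(x')+\sum_{j\in\ZZ/\ell}\bigl\langle\gamma_j(x^{(j)}),\,x^{(j+1)}\bigr\rangle.
\end{equation}
Here $f_0$ is a general form of degree $d$, the $\gamma_j\colon\CC^4\to\CC^4$ are general homogeneous maps of degree $d-1$, and $\langle\ ,\ \rangle$ is the standard bilinear form.

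\begin{lemma}
The hypersurface $B$ is smooth, and all points of $Y$ are good.
\end{lemma}

\begin{proof}
Smoothness is an open condition, so one example suffices. Take $f_0$ to be a Fermat form, and let each $\gamma_j$ raise the coordinates to the power $d-1$. Then $f-f_0$ is a sum of four copies of $\sum_j m_j$ in disjoint variables, where $m_j=\xi_j^{d-1}\xi_{j+1}$. At a critical point of this form,
\[
(d-1)\xi_j^{d-2}\xi_{j+1}+\xi_{j-1}^{d-1}=0\qquad\text{for all }j.
\]
If one $\xi_j$ vanishes, they all do. Otherwise $m_{j-1}=(1-d)m_j\ne0$ for all $j$, which gives $(1-d)^\ell=1$, a contradiction.

The Hessian of $f_0$ and the Jacobian matrices of the $\gamma_j$ are submatrices of the Hessian of $f$. At each point of $\PP^n$ some block of coordinates is nonzero, so Lemma \ref{rank} gives the second claim.
\end{proof}

Let $M=|(1-d)^\ell-1|$ and $\Gamma=\frac1M\ZZ/\ZZ$. For $\theta\in\Gamma$, the elements $\theta_j=(1-d)^j\theta$ depend only on $j\in\ZZ/\ell$, and they satisfy
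\begin{equation}\label{E:theta}
(d-1)\theta_j+\theta_{j+1}=0\quad\text{in }\RR/\ZZ.
\end{equation}
Let $g_\theta$ fix $x'$ and multiply $x^{(j)}$ by $e^{2\pi i\theta_j}$. It preserves \eqref{E:klein}, and $g_\theta^b=g_{b\theta}$. Let $S\subset\Gamma$ be the set of those $\theta$ for which $g_\theta$ has a fixed point of truncated age at most $1$.

\begin{lemma}\label{count}
We have $|S|\le d\cdot2^{d+\ell}$.
\end{lemma}

\begin{proof}
Let $\theta\in S$, and let $y$ be a fixed point with $\age'_y(g_\theta)\le1$. Choose a coordinate that does not vanish at $y$, and let $e^{2\pi i\varphi}$ be its eigenvalue. Let $\lambda_j\in[0,1)$ be the fractional part of $\theta_j-\varphi$. If $\lambda_j>0$, the block $x^{(j)}$ contributes four functions of exponent $\lambda_j$ to \eqref{E:u}. By \eqref{E:three}, at least one of the four is counted in the truncated age. Hence $\sum_j\lambda_j\le1$.

Let $\psi\in[0,1)$ be the fractional part of $-d\varphi$. By \eqref{E:theta}, there are integers $k_j$ with
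\begin{equation}\label{E:digits}
(d-1)\lambda_j+\lambda_{j+1}=\psi+k_j.
\end{equation}
They are nonnegative, and $\sum k_j\le d\sum\lambda_j\le d$. So there are at most $\binom{d+\ell}{\ell}\le2^{d+\ell}$ possible vectors $(k_j)$.

Since $(1-d)^\ell\ne1$, the system \eqref{E:digits} has a unique real solution $(\lambda_j)$ for given $\psi$ and $(k_j)$. Changing $\psi$ adds a constant vector to the solution. Therefore $(k_j)$ determines $\lambda_1-\lambda_0$. This difference is congruent to $\theta_1-\theta_0=-d\theta$ modulo $\ZZ$, which leaves at most $d$ possibilities for $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $\tau(M)$ be the number of divisors of $M$, and let $b_0$ be the largest integer less than $M/(\tau(M)|S|)$. Multiplication by $b$ on $\Gamma$ has a kernel of order $\gcd(b,M)$. So the number of $\theta\in\Gamma$ such that $b\theta\in S$ for some $1\le b\le b_0$ is at most
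\[
|S|\sum_{b=1}^{b_0}\gcd(b,M)\ \le\ |S|\sum_{e\mid M}e\cdot\frac{b_0}{e}\ =\ |S|\,b_0\,\tau(M)\ <\ M.
\]
Choose $\theta$ outside this set, and let $X_K$ be the twist of $Y$ by $g_\theta$. Proposition \ref{criterion} excludes every $b\le b_0$. With Lemma \ref{count}, this gives
\[
\mu(X_K)\ \ge\ \frac{M}{\tau(M)\,d\,2^{d+\ell}}.
\]
Finally, $\log M=(\frac14+o(1))\,n\log n$, while $\tau(M)=M^{o(1)}$ and $d\,2^{d+\ell}=e^{O(n)}$.
\end{proof}

\begin{remark}
The exponent $1/4$ is exact for these examples. The quotient $V/\langle\sigma\rangle$ is a klt model with relatively ample anticanonical class. The multiplicity of its central fiber is the order of $g_\theta$, which is at most $M$.
\end{remark}

\section{Semistable models of cubics and intersections of quadrics}

In this section, we prove Theorem \ref{positive}. Thus $X_K$ is defined by $r$ forms of degree $d$ in $N>rd^2$ variables, where either $d=2$, or $d=3$ and $r=1$.

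\subsection{The numerical condition}
Let $\mathfrak D$ be the discriminant of $r$-tuples of forms of degree $d$. It is a homogeneous $\SL_N\times\SL_r$-invariant polynomial of positive degree, which is nonzero on smooth complete intersections; see \cite{Ben}. Following Koll\'ar \cite{Kol}, choose in the $\GL_N(K)\times\GL_r(K)$-orbit of the equations of $X_K$ a tuple $F$ with coefficients in $R$ that minimizes $\ord_t\mathfrak D(F)$. Let $X=\{F=0\}$, and write $\bar F$ for the reduction of $F$ modulo $t$.

\begin{lemma}\label{ss}
Let $U\subset\CC^r$ be a subspace of dimension $b>0$. Suppose that the forms $\beta\cdot\bar F$, for $\beta\in U$, all vanish on a linear subspace of codimension $a$ in $\CC^N$. Then $a>db$.
\end{lemma}

\begin{proof}
After linear changes, $\bar F_1,\dots,\bar F_b$ lie in $(x_1,\dots,x_a)$. Multiply $x_1,\dots,x_a$ by $t$, and divide $F_1,\dots,F_b$ by $t$. The coefficients stay in $R$, and $\ord_t\mathfrak D$ changes by
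\[
\deg\mathfrak D\cdot\Bigl(\frac{da}{N}-\frac br\Bigr).
\]
This is nonnegative by minimality, so $a\ge Nb/(rd)>db$.
\end{proof}

\begin{prop}\label{rational}
The cone $C=\{\bar F=0\}\subset\CC^N$ is an integral complete intersection with rational singularities.
\end{prop}

The proposition implies Theorem \ref{positive}. Indeed, it shows that $X$ is flat over $R$, and that $X_0$ is a Gorenstein Fano variety with rational, hence canonical, singularities \cite[Corollary 5.24]{KM}. The pair $(X,X_0)$ is then plt near $X_0$ \cite[Theorem 5.50]{KM}. So an exceptional divisor $E$ centered in $X_0$ has log discrepancy on $X$ greater than $\ord_E(t)\ge1$. As $X_K$ is smooth, $X$ is terminal.

\subsection{Proof of Proposition \ref{rational} for cubics}
We use a Taylor expansion, as in \cite{KLP}. By Lemma \ref{ss}, $\bar F\ne0$. Let $y$ be a general point of a component of the singular locus of $C$, and let $a$ be the codimension of that component in $\CC^N$. Choose local equations $p_1,\dots,p_a$ of the component at $y$. Then $\bar F\in(p_1,\dots,p_a)^2$ near $y$.

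Expand this relation at $y$ and take the terms of degree $3$. The cubic part of $\bar F(y+x)$ is $\bar F(x)$. On the other side, every term of degree $3$ contains the linear part of some $p_j$. Hence $\bar F$ vanishes on a linear subspace of codimension $a$, and $a\ge4$ by Lemma \ref{ss}.

It follows that $C$ is integral, and that its section by a general $4$-dimensional subspace is the cone over a smooth cubic surface. This section has rational singularities. By Elkik's theorem \cite{Elk}, $C$ has rational singularities near the origin, and hence everywhere.

\subsection{Proof of Proposition \ref{rational} for quadrics}
For $L\ge1$, set $O_L=\CC[s]/(s^L)$, and consider the jet scheme
\[
J_L=\{y\in O_L^N:\bar F(y)=0\}.
\]
We show that $J_L$ is irreducible of dimension $(N-r)L$. For $L=1$, the argument is that of Heath-Brown \cite{HB}.

The scheme $J_L$ is defined by $rL$ quadrics in $NL$ variables. Their linear combinations are the forms
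\[
q_\alpha(y)=\text{the coefficient of $s^{L-1}$ in }\alpha\cdot\bar F(y),\qquad\alpha\in O_L^r.
\]

\begin{lemma}\label{strata}
For every $\rho$, each component of $\{\alpha\ne0:\rk q_\alpha=\rho\}$ has dimension less than $\rho/2$.
\end{lemma}

\begin{proof}
Let $G(\alpha)$ be the Gram matrix of $\alpha\cdot\bar F$ over $O_L$. In a suitable basis $v_1,\dots,v_N$, it is diagonal with entries $s^{e_1},\dots,s^{e_N}$, where $0\le e_i\le L$. Then
\[
\rk q_\alpha=\sum_{i=1}^N(L-e_i)=\sum_{l=1}^L\rho_l,\qquad\text{where }\rho_l=\#\{i:e_i<l\}.
\]
Let $\Sigma$ be a reduced component of the locus of nonzero $\alpha$ with given $(e_i)$. It is stable under scaling, so $\dim\Sigma>0$. Let $\alpha'$ be a tangent vector to $\Sigma$ at a smooth point $\alpha$.

The map $G$ is linear and sends $\Sigma$ into one congruence orbit of $\GL_N(O_L)$. Hence $G(\alpha')=W^TG(\alpha)+G(\alpha)W$ for some matrix $W$. In the basis $v_i$, the $(i,j)$ entry of $G(\alpha')$ is therefore divisible by $s^{\min(e_i,e_j)}$.

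Suppose that $\alpha'\equiv s^{l-1}\beta\pmod{s^l}$, with $\beta\in\CC^r$. Then $\beta\cdot\bar F$ vanishes on the span of the vectors $v_i\bmod s$ with $e_i\ge l$. This span has codimension $\rho_l$. Let $\delta_l$ be the dimension of the space of all such $\beta$. By Lemma \ref{ss}, either $\delta_l=0$ or $2\delta_l<\rho_l$. Since $\sum\delta_l=\dim\Sigma>0$, we get $2\dim\Sigma<\sum\rho_l$.
\end{proof}

Fix $L$. Spread out the equations and reduce them to a finite field of odd characteristic. We can do this without changing the dimensions of the rank strata, or the number and dimensions of the geometric components of $J_L$. For a finite extension $\FF_q$ and a nontrivial additive character $\chi$, we have
\[
\#J_L(\FF_q)=q^{-rL}\sum_\alpha\sum_y\chi(q_\alpha(y)).
\]
The inner sum is a Gauss sum of absolute value $q^{NL-\rk q_\alpha/2}$. Separating $\alpha=0$ and using Lemma \ref{strata}, we obtain
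\[
\#J_L(\FF_q)=q^{(N-r)L}\bigl(1+O(q^{-1/2})\bigr).
\]
By the Lang--Weil estimates, $J_L$ has exactly one component of dimension $(N-r)L$, and none of larger dimension. It has none of smaller dimension, because it is defined by $rL$ equations. So $J_L$ is irreducible.

For $L=1$, this shows that $C$ is an irreducible complete intersection. For $L=2$, it shows that the general tangent space of $C$ has dimension $N-r$. Thus $C$ is generically reduced, and hence reduced. By Musta\c t\u a's theorem \cite[Theorem 0.1]{Mus}, a locally complete intersection variety all of whose jet schemes are irreducible has rational singularities. \qed

\section{Questions and conjectures}\label{questions}

\subsection{Growth of the least multiplicity}
Our examples acquire good reduction after a base change, so $\mu(X_K)$ is at most the order of an automorphism of a smooth Fano variety. Other degenerations could give larger values.

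\begin{question}
Is $\mu(X_K)\le n^{O(n)}$ for all smooth Fano $n$-folds over $K$? Is $\mu(X_K)=1$ for all smooth Fano threefolds?
\end{question}

\subsection{Higher degree}
The proof of Theorem \ref{positive} does not extend to degree $4$. For example, a semistable quartic can reduce to the square of a quadric in any number of variables. We expect that this is repaired by allowing models in larger weighted projective spaces, as is done for del Pezzo surfaces in \cite{Cor,AFK}.

\begin{conj}
Let $X_K\subset\PP^{N-1}_K$ be a smooth complete intersection of degrees $d_1,\dots,d_r$, with $N>\sum d_i^2$. Then $X_K$ has a model $X$ such that $-K_X$ is relatively ample and $X_0$ is a normal variety with klt singularities.
\end{conj}

\end{document}
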